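\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{propo}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{assum}{Hypothesis}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\title[Non-normal polynomials in tensor representations]{Eigenvalues of non-normal polynomials in tensor representations of Haar unitary matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U_1,\dots,U_r$ be independent $N\times N$ Haar unitary matrices and let $\pi$ be an irreducible polynomial representation of $U(N)$ of degree $1\le t\le N^{o(1)}$, for instance a symmetric or an exterior power. We prove that the empirical eigenvalue distribution of every polynomial in the $\pi(U_i)$'s and their adjoints converges to the Brown measure of the same polynomial in free Haar unitaries. The same holds for the tensor powers $U_i^{\ot t}$, which have size $N^t$ but depend on only $O(N^2)$ random parameters. The proof does not estimate the least singular value of the random matrix. Instead, we attach a few nilpotent chains to the $U_i$'s, show by a moment computation that they remove all the very small singular values, and check that a modification of small rank cannot increase the determinant by much.
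\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the spectrum of non-normal random matrices which are much larger than the source of their randomness.

Let $U_1,\dots,U_r$ be independent $N\times N$ Haar unitary matrices and let $P$ be a non commutative polynomial in $r$ unitary variables and their inverses. As $N\to\infty$, the matrix
\begin{equation}\label{model}
P\big(U_1^{\ot t},\dots,U_r^{\ot t}\big)
\end{equation}
converges in $*$-distribution to $P(u_1,\dots,u_r)$, where the $u_i$'s are free Haar unitaries. The problem is to decide whether its eigenvalues are asymptotically distributed according to the Brown measure \cite{Brown} of this operator. Convergence in $*$-distribution does not answer the question, since one very small singular value is enough to change the exponential order of a determinant. We give a positive answer for every $P$, for every $t\le N^{o(1)}$, and in each irreducible component of the tensor power (Theorem \ref{thm:esd} and Corollary \ref{cor:tensor}).

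For matrices acting on $\C^N$ itself, this type of question has a long history. After the Single Ring Theorem \cite{GKZ} and the case of sums of Haar unitary matrices \cite{BD}, Belinschi, \'Sniady and Speicher \cite{BSS} conjectured convergence to the Brown measure for all polynomials in GUE or Wigner matrices. Polynomials in Ginibre matrices without adjoints were treated by Cook, Guionnet and Husson \cite{CGH} in degree two and by Han \cite{Han1} in any degree. Very recently, Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} settled the GUE case, and Han \cite{Han2} the case of Wigner and i.i.d.\ matrices whose entries have bounded densities and $2+\ep$ moments. In all these models, the number of random parameters is comparable to the number of entries. In \eqref{model}, it is smaller than the number of \emph{rows} as soon as $t\ge3$.

What is known for tensor representations concerns operator norms. Strong convergence was proved by Bordenave and Collins \cite{BC}, and extended to degrees $t\le N^{c}$ by Magee and de la Salle \cite{MS} and by Chen, Garza-Vargas and van Handel \cite{CGV}. It confines the eigenvalues to a neighborhood of the spectrum of the limit, but does not say how they are distributed there. We know of no earlier result on this distribution for a non-normal polynomial such as $U_1^{\ot t}+U_2^{\ot t}$, for any $t\ge2$.

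One step of our proof is related to the paper of Benaych-Georges, C\'ebron and Rochet \cite{BCR}. They observed that, after Haar integration, linear functions of a random matrix have Gaussian-like moments against test matrices about which little more than a Euclidean norm is known. They applied this to low rank perturbations, where a Jordan block acts through the single resolvent entry that joins its two ends. We use a variant of the first idea, and a construction that resembles the second, with a different purpose. Our test matrices are the projections onto the approximate kernel and cokernel of $P-z$, over which we have almost no control. Our perturbation is a long nilpotent chain, attached to the $U_i$'s by its two ends. A second and fourth moment computation (Proposition \ref{prop:moments}) shows that the chain connects these two spaces with a large rank. A few chains thus play the role of the Gaussian regularization of \'Sniady \cite{Sniady}. Unlike additive noise, they can be obtained by evaluating the \emph{same} polynomial at slightly larger matrices, and this allows us to come back to the Haar measure.

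We also borrow Higman's linearization \cite{Higman} and the polynomial method of \cite{CGTV}. The construction in Lemma \ref{lem:aux} was suggested by Kielak's inversion of group ring elements on finite covers \cite{Kielak}.

Section \ref{sec:results} contains the statements and Section \ref{sec:proofs} their proofs. An inequality on polynomials of unitary matrices is left to an appendix.

\medskip
\noindent{\bf Notation:} $\Tr$ is the trace, $\tr$ the normalized trace, $\|\cdot\|$ the operator norm and $\|\cdot\|_2$ the (non normalized) Hilbert--Schmidt norm. The constants $C,c>0$ may depend on $P$ and $z$, but not on $N$ or $t$. A quantity is called \emph{tame} if it is at most $\exp(N^{o(1)})$.

\section{Main results}\label{sec:results}

\subsection{General results}
Let $F$ be the free group on $u_1,\dots,u_r$ and $\tau$ the trace of its von Neumann algebra. For $L\in M_m(\C F)$, we set
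$$\log\Delta(L):=(\Tr\ot\tau)\log|L|\in[-\infty,\infty).$$
The Brown measure of $P\in\C F$ is the compactly supported probability measure $\mu_P$ such that $\int\log|z-w|\,\mu_P(dw)=\log\Delta(P-z)$ for all $z$. If $V$ is a representation of $F$, then $L(V)$ is the matrix obtained by replacing each $g\in F$ by $V(g)$.

For a partition $\lambda$ of $t$, let $\pi_\lambda$ be the associated irreducible representation of $GL_N(\C)$, on a space $H_\lambda\subset(\C^N)^{\ot t}$ of dimension $d_\lambda$.

\begin{assum}\label{hyp}\noindent
\begin{itemize}
\item[(a)] $U_1,\dots,U_r$ are independent and Haar distributed on $U(N)$. We denote by $U$ the representation of $F$ that they define.
\item[(b)] $\lambda$ is a partition of an integer $t\ge1$, both depending on $N$, and $\log t=o(\log N)$.
\end{itemize}
\end{assum}

We write $\pi,H,d$ for $\pi_\lambda,H_\lambda,d_\lambda$, and $\pi U$ for $\pi\circ U$.

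\begin{theo}\label{thm:det}
Under Hypothesis \ref{hyp}, for every $P\in\C F$ and Lebesgue almost every $z\in\C$,
$$\frac1d\log\big|\det\big(P(\pi U)-z\big)\big|\;\longrightarrow\;\log\Delta(P-z)\qquad\text{in probability.}$$
\end{theo}

\begin{theo}\label{thm:esd}
Under Hypothesis \ref{hyp}, for every $P\in\C F$, the empirical eigenvalue distribution of $P(\pi U)$ converges weakly in probability to $\mu_P$.
\end{theo}

\subsection{Tensor powers and sums of unitary matrices}

\begin{cor}\label{cor:tensor}
If $t\ge1$ and $\log t=o(\log N)$, then the empirical eigenvalue distribution of \eqref{model} converges weakly in probability to $\mu_P$.
\end{cor}

The Brown measure of $u_1+\dots+u_r$ was computed in \cite{HL}. This gives the following extension of the unitary case of \cite{BD}, which corresponds to $t=1$.

\begin{cor}\label{cor:sum}
Under Hypothesis \ref{hyp}, for $r\ge2$, the empirical eigenvalue distribution of $\pi(U_1)+\dots+\pi(U_r)$ converges weakly in probability to the measure with density
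$$\frac{r^2(r-1)}{\pi\,(r^2-|z|^2)^2}\,\mathbf 1_{|z|\le\sqrt r}.$$
\end{cor}

\begin{rem}
The polynomial $P$ may contain adjoints, but $\pi$ has to be a polynomial representation. Mixed tensors $U^{\ot t}\ot\ol U^{\ot t'}$ are not covered, because the weights used in Lemma \ref{lem:aux} can cancel between a representation and its dual.
\end{rem}

\section{Proofs of Theorem \ref{thm:det} and Theorem \ref{thm:esd}}\label{sec:proofs}

\subsection{Preliminary results}
We shall use the two following theorems.
\begin{itemize}
\item[(A)] (Sauer \cite{Sauer}.) If $L\in M_m(\C F)$ is injective on $\ell^2(F)^m$, then there are $C,a>0$ such that $(\Tr\ot\tau)\mathbf 1_{[0,\eta]}(|L|)\le C\eta^a$ for all $\eta>0$.
\item[(B)] (Magee and de la Salle \cite{MS}.) Let $x\in\C F$. With probability tending to one, for all $1\le j+j'\le N^{1/50}$, the norm of $x(U^{\ot j}\ot\ol U^{\ot j'})$ on the orthogonal complement of the $U(N)$-invariant vectors is at most $\|x\|_{\ell^2(F)\to\ell^2(F)}+o(1)$.
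\end{itemize}

Throughout, $\mu$ runs over the partitions obtained by removing one box from $\lambda$. There are at most $t$ of them, and each one comes with an isometric intertwiner $\iota_\mu:H\to\C^N\ot H_\mu$. Let $p_\mu=f^\mu/f^\lambda$ be the ratio of the numbers of standard tableaux, so that $\sum p_\mu=1$. For $W,E\in M_N(\C)$,
\begin{equation}\label{branch}
\partial\pi(W;E):=\frac{\mathrm d}{\mathrm dx}\Big|_{x=0}\pi(W+xE)=t\sum_\mu p_\mu\,\iota_\mu^*\big(E\ot\pi_\mu(W)\big)\iota_\mu .
\end{equation}
Indeed, the derivative of $(W+xE)^{\ot t}$ is $t$ times the average of the conjugates of $E\ot W^{\ot(t-1)}$ under $\mathfrak S_t$. In the Schur--Weyl decomposition, this average is the normalized partial trace over the $\mathfrak S_t$-module, which we compute in Young's basis. The existence of $\iota_\mu$ and the hook content formula give
\begin{equation}\label{dims}
d\le Nd_\mu\le2td .
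\end{equation}

The next lemma is a crude form of the polynomial method of \cite{CGTV}.

\begin{lemma}\label{lem:rat}
Let $\varphi$ be a rational function whose denominator divides $\prod_{|j|<n}(N+j)^{3n}$. Suppose that $|\varphi(N)|\le1$ for all integers $N\ge n$ and that $\varphi(N)=O(N^{-s})$ as $N\to\infty$, for an integer $s\ge1$. Then $|\varphi(N)|\le4(C_0n^8/N)^s$ for all integers $N\ge n$, where $C_0$ is universal.
\end{lemma}

\begin{proof}
Write $\varphi(N)=A(1/N)/B(1/N)$, with $B(x)=\prod_{0<j<n}(1-j^2x^2)^{3n}$ and $\deg A\le e:=6n^2$. Let $N_0=4e^2$. We may assume $N\ge N_0$. On $I=[0,1/N_0]$ we have $1/2\le B\le1$, and each point is within $N_0^{-2}$ of the inverse of an integer $\ge N_0$. Markov's inequality $\sup_I|A'|\le2e^2N_0\sup_I|A|$ thus yields $\sup_I|A|\le2$. As $A$ vanishes to order $s$ at $0$, applying this inequality $s$ times gives $|A(x)|\le2(2e^2N_0x)^s$ on $I$.
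\end{proof}

A \emph{pencil} is a matrix $L=\sum_{i=1}^ra_iu_i$ with $a_i\in M_m(\C)$. We set
$$\eta:=N^{-1/400},\qquad T:=L(\pi U),\qquad\Lambda_N:=\frac1{2d}\log\det(T^*T+\eta^4),$$
and we denote by $\Tr_1$ the partial trace over the first factor $\C^N$ of a tensor product.

\begin{propo}\label{prop:flat}
Let $L$ be a pencil with $\Delta(L)>0$. Then $\Lambda_N\to\log\Delta(L)$ in probability. Moreover, there is $b\in(0,1/400]$ such that, with probability tending to one,
\begin{equation}\label{flat}
\Tr_1\mathbf 1_{[0,\eta]}\big(|L(U^{\ot t})|\big)\le N^{1-2b}I,\qquad
\Tr_1\mathbf 1_{[0,\eta]}\big(|L(U^{\ot t})^*|\big)\le N^{1-2b}I .
\end{equation}
\end{propo}

\begin{proof}
The spectrum of $L^*L$ lies in a fixed interval $[0,K]$ in every unitary representation. Let $h$ be a real polynomial of degree at most $q=\lfloor N^{1/50}\rfloor$, let $\|h\|$ be its sup norm on $[0,K]$, and write $h(L^*L)=\sum_g\hat h(g)g$. Consider
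$$Z_0=\sum_{g\ne1}\tr\hat h(g)\,\tr\pi(U(g)),\qquad Z=\sum_{g\ne1}\tr U(g)\cdot\hat h(g)\ot U(g)^{\ot(t-1)} .$$
They are, respectively, $\tr h(T^*T)$ and $N^{-1}\Tr_1h(L^*L)(U^{\ot t})$ minus their free counterparts, so both are bounded by $2\|h\|$.

Freeze $h$ and $\lambda$ and let $N$ vary. Expanding the character of $\pi$ in power sums, we see that $Z_0^2$ and $\tr Z^{2t}$ are combinations of products of traces of words with total length at most $n:=4qt^2$, divided by $d^2$ or by at most $3t$ factors $N$. By the Weingarten calculus \cite{CS} and the hook content formula, their expectations are rational in $N\ge n$, with denominators as in Lemma \ref{lem:rat}. For $g\ne1$, all moments of $\Tr U(g)$ are bounded in $N$ \cite{MSS}. Hence these expectations are $O(N^{-1})$ and $O(N^{-2t})$, and the lemma gives
$$\E Z_0^2\le C\|h\|^2n^8/N,\qquad\E\|Z\|^{2t}\le4mN^{t-1}\big(C\|h\|n^8/N\big)^{2t}.$$
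As $n^8=N^{4/25+o(1)}$, if $\|h\|=O(\log N)$ then $Z_0\to0$ in $L^2$ and $\mathbb P(\|Z\|>N^{-1/4})\to0$.

By Jackson's theorem, every $\eta^{-4}$-Lipschitz function on $[0,K]$ is within $CN^{-1/100}$ of such a polynomial. The function $\log(x+\eta^4)$ gives the first claim. A function between $\mathbf 1_{[0,\eta^2]}$ and $\mathbf 1_{[0,4\eta^2]}$ gives, with (A), the first bound of \eqref{flat}. The second one is obtained in the same way from $LL^*$.
\end{proof}

\subsection{Reduction to irreducible pencils}\label{sec:red}
Fix $z$ such that $Q:=P-z$ satisfies $\Delta(Q)>0$, which holds for almost every $z$. By adding a row and a column, one can replace an entry $x+yy'$ or $x+yu_i^{-1}$ of a matrix by the block
$$\begin{pmatrix}x&-y\\y'&1\end{pmatrix}\qquad\text{or}\qquad\begin{pmatrix}x&-y\\1&u_i\end{pmatrix},$$
of which it is a Schur complement. After finitely many such steps \cite{Higman}, $Q$ becomes a matrix $a_0+\sum a_iu_i$. We multiply this matrix by a new free generator $u_0$ and take $u_0,u_0u_1,\dots,u_0u_r$ as a new basis, whose images are again independent Haar matrices. After relabeling, we have a pencil.

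A pencil of size $m$ is \emph{irreducible} if there are no subspaces $E,E'$ with $0<\dim E=\dim E'<m$ and $a_iE\subset E'$ for all $i$. In suitable orthonormal bases, any pencil is block triangular with irreducible square diagonal blocks. Both $|\det|$, in unitary representations, and $\Delta$ (see \cite{HS}) are multiplicative over these blocks and unchanged by the steps above. So we fix one diagonal block $L=\sum a_iu_i$, which has $\Delta(L)>0$, and we have to prove
\begin{equation}\label{goal}
\frac1d\log|\det T|\longrightarrow\log\Delta(L)\qquad\text{in probability.}
\end{equation}
The upper bound is given by Proposition \ref{prop:flat}.

Recall the Magnus embedding $u_i\mapsto1+\xi_i$ of $F$ into $\Z\langle\langle\xi_1,\dots,\xi_r\rangle\rangle$. List the non constant monomials by non decreasing degree, and call \emph{coordinates} of $g\in F$ its coefficients on them. The lexicographic order on coordinates is bi-invariant, and the series $\sum c_gg$ with well-ordered support form a division ring \cite{Neumann}. Over this ring $Q$ is invertible, hence so is $L$, and
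\begin{equation}\label{inverse}
L^{-1}=XQ^{-1}X'+X''
\end{equation}
for some fixed matrices $X,X',X''$ over $\C F$. This formula also holds in every finite-dimensional representation in which $Q$ is invertible. Let $\gamma_i\in M_m(\C)$ be the coefficient of $u_i^{-1}$ in $L^{-1}$. The constant terms of $L^{-1}L$ and $LL^{-1}$ give
\begin{equation}\label{gamma}
\sum_i\gamma_ia_i=\sum_ia_i\gamma_i=I .
\end{equation}
Let $\Sigma\subset M_m(\C)\times F$ be the semigroup generated by the pairs $(c\,\gamma_ia_j,\,u_i^{-1}u_j)$, $c\in\C$.

\begin{lemma}\label{lem:dich}
One of the following holds.
\begin{itemize}
\item[(i)] Up to left and right multiplication by elements of $GL_m(\C F)$, $L$ is a matrix $L_0(h)$ of Laurent polynomials in a single element $h\ne1$ of $F$.
\item[(ii)] There is a finite family $(\beta_e,w_e)_{e\in\mathsf E}$ in $\Sigma$ such that the operator norms of the entries of $\sum_e(\beta_e\ot\ol{\beta_e})w_e$ add up to at most $1/4$, and such that for all $n\ge1$ and $X\in M_m(\C)$,
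\begin{equation}\label{frame}
c\|X\|_2^2\le\sum_{e_1,\dots,e_n}|\Tr(\beta_{e_n}\cdots\beta_{e_1}X)|^2\le C\|X\|_2^2 .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Let $E$ be a subspace invariant under all $\gamma_ia_j$, and $E'=\sum_ja_jE$. Then $\gamma_iE'\subset E$, and by \eqref{gamma},
$$\dim E=\sum_i\Tr_E(\gamma_ia_i)=\sum_i\Tr_{E'}(a_i\gamma_i)=\dim E'.$$
So $E$ is $0$ or $\C^m$. By Burnside's theorem, the first components of $\Sigma$ span $M_m(\C)$.

Take $(\beta_0,w_0)\in\Sigma$ with $\beta_0$ of minimal positive rank, and let $E_0$ be its range. For $(\beta,w)\in\Sigma$, minimality shows that $\beta_0\beta$ is either zero or bijective on $E_0$. Let $\mathcal S$ be the set of the elements $w_0w$ arising in the bijective case.

Suppose first that $\mathcal S$ is commutative, hence contained in an infinite cyclic group $K=\langle h\rangle$. For $x\in F/K$, let $E_x$ be the sum of the spaces $\beta E_0$ over $(\beta,w)\in\Sigma$ with $wK=x$. These spaces span $\C^m$. Their sum is direct, because for each $(\beta',w')\in\Sigma$ the matrix $\beta_0\beta'$ vanishes on all of them but one, and the matrices $\beta_0\beta'$ have no common kernel. Put $E'_y=\sum_ja_jE_{u_j^{-1}y}$. Then $\gamma_iE'_y\subset E_{u_i^{-1}y}$, so \eqref{gamma} gives $\C^m=\bigoplus_yE'_y$. The block of $L$ from $E_x$ to $E'_y$ involves only the $u_j$'s with $u_jx=y$. Multiplying rows and columns by coset representatives, we get (i).

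Otherwise, two elements $g,h$ of $\mathcal S$ do not commute, and the $g^jh^j$, $j\ge1$, are free. There are $(\theta_j,g^jh^j)\in\Sigma$ with $\|\theta_j\|=1$, and $\theta_j\to\theta_\infty$ along a subsequence. Fix finitely many $(\kappa_l,v_l)\in\Sigma$ such that the $\kappa_l$'s span $M_m(\C)$. Consider the family
$$\big(n^{-1/2}\kappa_l\theta_j\kappa_{l'},\;v_l\,g^jh^j\,v_{l'}\big),$$
where $j$ runs over the terms of rank $n+1,\dots,2n$ of the subsequence. A sum of $n$ free generators has norm at most $2\sqrt n$ \cite{AO}, so $\sum(\beta_e\ot\ol{\beta_e})w_e$ tends to $0$ in norm as $n\to\infty$. On the other hand, the $\beta_e$'s span $M_m(\C)$, so the map $S(X)=\sum\beta_e^*X\beta_e$ is strictly positive, and it converges to a strictly positive map. Its spectral radius therefore stays away from $0$. Take $n$ large and rescale the family so that this radius is $1$. The norm condition then holds.

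By the Perron--Frobenius theorem, $S$ has a positive definite fixed point, so that $cI\le S^j(I)\le CI$ for all $j\ge0$. Summing over $e_n$ first, we see that the sum in \eqref{frame} is comparable to $\Tr(X^*S^{n-1}(I)X)$.
\end{proof}

In case (i), if $\det L_0$ has no zero on the unit circle, then $\|T^{-1}\|\le C$ and \eqref{goal} follows from Proposition \ref{prop:flat}. Suppose that it has such a zero $\zeta$. By Hall's theorem \cite{Hall}, $h$ belongs to a basis of a subgroup of finite index. Let $\sigma_{h,\zeta}$ be induced from the character which maps $h$ to $\zeta$ and the rest of this basis to $1$. Then $L(\sigma_{h,\zeta})$ is singular, so $z$ is an eigenvalue of $P(\sigma_{h,\zeta})$. As $h$ and $\zeta$ vary, these eigenvalues lie in a countable union of semialgebraic sets of dimension at most one. We discard this null set of $z$'s, and assume (ii) from now on.

\subsection{An auxiliary representation}
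The chains will be built from copies of the following non unitary representation.

\begin{lemma}\label{lem:aux}
For all $t\ge1$ and $\delta\in(0,1/2)$, there are a representation $\rho$ of $F$, whose dimension is at most $Ct^C$ and does not depend on $\delta$, a column vector $y$ and row vectors $x_1,\dots,x_r$ such that, for every finite-dimensional unitary representation $V$:
\begin{itemize}
\item[(a)] the norms of $\rho(u_i)$, $x_i$, $y$ and $L(\rho^{\ot j}\ot V)^{-1}$, $1\le j\le t$, are at most $\delta^{-Ct^C}$;
\item[(b)] $\big\|x_i\,L(\rho\ot V)^{-1}y-\gamma_i\ot V(u_i)^{-1}\big\|\le\delta$ for all $i$.
\end{itemize}
\end{lemma}

\begin{proof}
Up to multiplying $Q$ by a monomial and changing \eqref{inverse} accordingly, the least term of $Q=\sum_gc_gg$ is $1$. Truncate the Magnus series at a degree which separates the elements of the support of $Q$. Left multiplication is then an action of $F$ on the space $\Z^n$ of the remaining coordinates, with two properties:
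\begin{itemize}
\item $(gx-x)_\nu$ depends only on $g$ and on $x_{<\nu}=(x_1,\dots,x_{\nu-1})$;
\item if $g$ and $g'$ have the same first $\nu-1$ coordinates, then so do $gx$ and $g'x$, and $(gx-g'x)_\nu$ is the difference of the $\nu$-th coordinates of $g$ and $g'$.
\end{itemize}
Let $p_0$ be a large constant and $p$ a prime with $\max(t,p_0)<p\le2\max(t,p_0)$. For $x\in(\Z/p\Z)^n$, let $\omega(u_i,x)\in\Z^n$ be the lift of $u_ix-x$ with least absolute values. Extend $\omega$ to $F$ by $\omega(gh,x)=\omega(g,hx)+\omega(h,x)$. Then $\omega(g,x)\equiv gx-x$ modulo $p$, and $\omega(g,x)_\nu$ depends only on $g$ and $x_{<\nu}$. Put $[\omega]=\sum_\nu K^{n-\nu}\omega_\nu$, where $K=Ctp$ is an integer with $C$ large. For a small $\ep>0$, define
$$\rho_0(g)e_x=\ep^{[\omega(g,x)]}e_{gx}.$$

\emph{Invertibility.} For $\mathbf x=(x^1,\dots,x^j)$ with $j\le t$, put $\Omega(g,\mathbf x)=\sum_l\omega(g,x^l)$. Let $S_\nu(\mathbf x)$ be the set of the $g$'s in the support of $Q$ which minimize the first $\nu$ coordinates of $\Omega(g,\mathbf x)$ lexicographically. It depends only on $\mathbf x_{<\nu}$. By induction on $\nu$, its elements have the same first $\nu$ coordinates. Indeed, for $g,g'\in S_{\nu-1}(\mathbf x)$, the difference $\Omega(g,\mathbf x)_\nu-\Omega(g',\mathbf x)_\nu$ is congruent to $j$ times the difference of their $\nu$-th coordinates, and $j$ is invertible modulo $p$.

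Hence $S_n(\mathbf x)$ has a single element $g(\mathbf x)$, and the map $\mathbf x\mapsto g(\mathbf x)\mathbf x$ is unitriangular, thus bijective. By the choice of $K$, $g(\mathbf x)$ is also the unique minimizer of $[\Omega(g,\mathbf x)]$. Divide the block column $\mathbf x$ of $Q(\rho_0^{\ot j}\ot V)$ by $\ep^{[\Omega(g(\mathbf x),\mathbf x)]}$. Up to an error of norm $C\ep$, we obtain a block permutation matrix with blocks $c_{g(\mathbf x)}V(g(\mathbf x))$. So $\|Q(\rho_0^{\ot j}\ot V)^{-1}\|\le\ep^{-CK^n}$.

\emph{Entries of the inverse.} Take $j=1$, and let $g,h$ range over a fixed finite subset of $F$. Below, ``bounded'' means bounded independently of $p$, and residues are identified with their least lifts. If $x$ is bounded and $p_0$ is large, then $\omega(g',x)=g'x-x$ in $\Z^n$ for words $g'$ of bounded length, so $g(x)=1$.

Expand $Q(\rho_0\ot V)^{-1}$ in a Neumann series around the dominant part found above. Its block $(g0,h0)$ is a sum over paths from $h0$ to $g0$. A step goes from $g(x)x$ to $g'x$, with $g'\ne g(x)$ in the support of $Q$. It carries the factor
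$$-\frac{c_{g'}}{c_{g(x)}}\,\ep^{[\omega']}\,V\big(g'g(x)^{-1}\big),\qquad\omega'=\omega(g',x)-\omega(g(x),x).$$
Call \emph{level} of the step the index $\nu$ of the first non zero coordinate of $\omega'$. The \emph{weight} $[\omega']$ is then at least $K^{n-\nu}/2$.

Let $\omega^*=\omega(gh^{-1},h0)$. We claim that every path of total weight at most $[\omega^*]$ has bounded length. Assume, by induction on $\nu$, that the number of steps of level $<\nu$ is bounded, that the coordinates $<\nu$ stay bounded along the path, and that $\sum\omega'$ agrees with $\omega^*$ in these coordinates. Then $\omega'_\nu$ is bounded for each step. In the difference $\sum[\omega']-[\omega^*]$, the coordinates $<\nu$ cancel. The other coordinates of $\omega^*$ and of the steps of level $<\nu$ contribute $O(K^{n-\nu})$, and steps of level $>\nu$ contribute positively. So the number of steps of level $\nu$ is bounded. Consequently the $\nu$-th coordinate stays bounded along the path, and $\sum\omega'_\nu$ is bounded. Being congruent to $\omega^*_\nu$, it is equal to it. This proves the claim.

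These paths therefore have weight exactly $[\omega^*]$, and they are products of boundedly many elements $g'\ne1$ of the support of $Q$. For $p_0$ large they include the finitely many such factorizations of $gh^{-1}$. Let $\sigma$ be the regular representation of a finite quotient of $F$ in which a large enough fixed ball injects, and $\rho=\rho_0\ot\sigma$. Put $y_h=\rho(h)(e_0\ot e_1)$, and let $x_g$ be the multiple of a coordinate functional such that $x_gy_g=1$. The factor $\sigma$ removes the short paths whose product is not $gh^{-1}$. The paths of a given larger weight $W$ have length at most $W$. Hence, if $\check c(w)$ is the coefficient of $w$ in $Q^{-1}$,
$$\big\|x_g\,Q(\rho\ot V)^{-1}y_h-\check c(gh^{-1})V(gh^{-1})\big\|\le\sum_{W>[\omega^*]}C^W\ep^{W-[\omega^*]}\le C^{K^n}\ep ,$$
where $C$ is enlarged in the last bound.

We have $x_g\rho(g')=x_{g'^{-1}g}$, $\rho(g')y_h=y_{g'h}$, and $x_gy_h=\mathbf 1_{g=h}$ for short words. So by \eqref{inverse} the same estimate holds for $L^{-1}$. We conclude with $y=y_1$, $x_i=x_{u_i^{-1}}$ and $\ep=\delta C^{-K^n}$ for a larger $C$.
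\end{proof}

\subsection{Removing the small singular values}
Let $k=\lceil N^{1-b}\rceil$, $s_0=\lceil20\log_2(Nd)\rceil$ and $\ell=s_0^2$. Note that $\ell=N^{o(1)}$. Let $\Xi$ denote a collection of matrices
$$\Xi^{1}_e\in\C^{k\times N},\qquad\Xi^l_e\in\C^{k\times k}\quad(2\le l\le\ell),\qquad\Xi^{\ell+1}_i\in\C^{N\times k},$$
where $e\in\mathsf E$ and $1\le i\le r$. The upper index is called the \emph{layer}. For $\alpha=(i,e_\ell,\dots,e_1)$, put
$$E_\alpha=\Xi^{\ell+1}_i\Xi^\ell_{e_\ell}\cdots\Xi^1_{e_1},\qquad b_\alpha=a_i\beta_{e_\ell}\cdots\beta_{e_1},\qquad w_\alpha=u_iw_{e_\ell}\cdots w_{e_1},$$
and define an operator on $\C^m\ot H$ by
\begin{equation}\label{defY}
Y(\Xi)=\sum_\alpha b_\alpha\ot\partial\pi\big(U(w_\alpha);E_\alpha\big).
\end{equation}
By (B) and Lemma \ref{lem:dich}(ii), with probability tending to one, we have for all $\mu,\mu'$
\begin{equation}\label{gap}
\Big\|\sum_e\beta_e\ot\ol{\beta_e}\ot(\pi_\mu\ot\ol{\pi_{\mu'}})(U(w_e))\Big\|\le\frac12
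\end{equation}
on the orthogonal complement of the $U(N)$-invariant vectors. Thus, in a second moment over $n$ consecutive layers, the word in $U$ can be replaced by a Haar unitary matrix, with an error of norm at most $C2^{-n}$. In this subsection, we fix $U$ satisfying \eqref{flat} and \eqref{gap}.

\begin{propo}\label{prop:moments}
Let $\mathcal R,\mathcal L\subset\C^m\ot H$ be subspaces of dimension $D\ge1$, with projections $\Pi_{\mathcal R},\Pi_{\mathcal L}$, such that $\|T\Pi_{\mathcal R}\|,\|T^*\Pi_{\mathcal L}\|\le2\eta^2$. There is a collection $\Xi$ of matrices with norms at most $N$ such that $\Pi_{\mathcal L}Y(\Xi)\Pi_{\mathcal R}$ has at least $cD/(t^4\ell)$ singular values larger than $cd^{-1/2}$.
\end{propo}

\begin{proof}
Take independent centered complex Gaussian entries, with variance $1/k$ in the layers $l\le\ell$ and variance $1$ in the last layer. The entries of all the $E_\alpha$'s are then orthonormal in $L^2$. Let $Y_0=\Pi_{\mathcal L}Y(\Xi)\Pi_{\mathcal R}$. We shall prove
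\begin{equation}\label{mom}
\E\Tr Y_0Y_0^*\ge cD\cdot\frac{DN}d,\qquad\E\Tr(Y_0Y_0^*)^2\le Ct^4\ell D\Big(\frac{DN}d\Big)^2 .
\end{equation}
This suffices, by the Paley--Zygmund inequality for a uniformly chosen singular value, since the norm constraint fails with probability at most $C\ell e^{-N}$.

\emph{Second moment.} Let $u\in\mathcal L$ and $v\in\mathcal R$ be unit vectors. Write $\iota_\mu u=\sum_ie_i\ot u_{\mu i}$ with $u_{\mu i}\in\C^m\ot H_\mu$, and similarly for $v$. By \eqref{branch},
$$\E|\langle u,Y(\Xi)v\rangle|^2=\sum_{i,j,\alpha}\Big|\sum_\mu tp_\mu\big\langle u_{\mu i},\big(b_\alpha\ot\pi_\mu(U(w_\alpha))\big)v_{\mu j}\big\rangle\Big|^2 .$$
Replacing $U(w_\alpha)$ by a Haar unitary matrix and averaging changes this sum by at most $Ct^22^{-\ell}$. By \eqref{frame} and \eqref{gamma}, $\sum_\alpha|\Tr b_\alpha X|^2\ge c\|X\|_2^2$. Schur orthogonality and \eqref{dims} then bound the averaged sum from below by $c\sum_\mu t^2p_\mu^2/d_\mu\ge cN/(2d)$. Summing over orthonormal bases gives the first half of \eqref{mom}.

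\emph{Fourth moment.} Fix $\mu$, and put $M=d_\mu$ and $\mathcal V=\C^m\ot H_\mu$. On $\C^N\ot\mathcal V$, consider
$$A=\iota_\mu\Pi_{\mathcal L}\iota_\mu^*,\qquad B=\iota_\mu\Pi_{\mathcal R}\iota_\mu^*,\qquad\mathcal Y=\sum_\alpha E_\alpha\ot K_\alpha,\quad K_\alpha=b_\alpha\ot\pi_\mu(U(w_\alpha)).$$
By \eqref{branch}, \eqref{dims} and the triangle inequality, it is enough to prove
\begin{equation}\label{four}
\E\Tr\big(A\mathcal YB\mathcal Y^*A\mathcal YB\mathcal Y^*\big)\le C\ell D^3/M^2 .
\end{equation}
If $\Pi=\mathbf 1_{[0,\eta]}(|L(U\ot\pi_\mu U)|)$, then $\|(I-\Pi)B\|\le2\eta$, so $B\le2\Pi+8\eta^2I$. The same argument applies to $A$. Hence \eqref{flat} gives
\begin{equation}\label{marg}
\Tr_1A\le kI,\qquad\Tr_1B\le kI .
\end{equation}

We apply Wick's formula to \eqref{four}. In each layer there are two pairings: type $\mathsf B$ pairs the factors 1--2 and 3--4, and type $\mathsf A$ pairs 1--4 and 2--3. Between two consecutive layers, the inner indices give a factor $k^2$ if the types agree and $k$ otherwise. So a sequence of types with $s$ changes contributes $k^{-s}\sum\Theta(K_{\alpha^1},\dots,K_{\alpha^4})$, where the sum is over the quadruples matched according to the types, and
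$$\Theta(X_1,\dots,X_4)=\sum\Tr\big(A_{i_4i_1}X_1B_{j_1j_2}X_2^*A_{i_2i_3}X_3B_{j_3j_4}X_4^*\big).$$
Here $A_{ii'},B_{jj'}\in\operatorname{End}(\mathcal V)$ are the blocks of $A$ and $B$. The $j$'s are paired according to the type of the first layer, and the $i$'s according to that of the last one.

A run of layers of constant type involves two free subwords, each used twice. By \eqref{frame}, the squared norms of the corresponding products of $\beta_e$'s add up to at most $C$, whatever the length of the run. So the sum over quadruples is a combination of values of $\Theta$ at contractions, with coefficients of total mass at most $C^{s+1}$. For contractions, $|\Theta|\le N^4mM$. There are at most $2\ell^s$ sequences with $s$ changes, and $C\ell/k\le1/2$. Hence the sequences with $s\ge s_0$ contribute $O(M^{-2})$ in total.

If $s<s_0$, then some $s_0$ consecutive layers $l\le\ell$ have the same type, say $\mathsf B$ (the other case is symmetric). In these layers, we replace the two words in $\pi_\mu U$ by independent Haar unitaries of $H_\mu$. Expanding the difference in matrix units and using \eqref{gap}, we see that the error is at most $C^{s+1}k^{-s}2^{-s_0}N^4M^9$, which again adds up to $O(M^{-2})$. The Haar average of the conjugates of $X\in\operatorname{End}(\mathcal V)$ is $M^{-1}\Tr_{H_\mu}(X)\ot I$. So we are left with $M^{-2}k^{-s}$ times a combination, of total mass at most $C^{s+1}$, of products
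$$\Big[\sum\Tr(B_{j_1j_2}Z_1)\Tr(B_{j_3j_4}Z_2)\Big]\cdot\Big[\sum\Tr(A_{i_4i_1}Z_3A_{i_2i_3}Z_4)\Big],$$
where the $Z$'s are contractions.

The matrices $(\Tr B_{jj'}Z)_{j,j'}$ have trace norm at most $D$, so the first bracket is at most $D^2$ for either pairing. If the last layer has type $\mathsf B$, the second bracket is $\Tr(A(I\ot Z_3)A(I\ot Z_4))$, which is at most $D$. Otherwise $s\ge1$, and the bracket is at most $\Tr(\Tr_1A)^2\le kD$ by \eqref{marg}. The total is at most
$$CD^3M^{-2}\Big(1+k\sum_{s\ge1}(C\ell/k)^s\Big)\le C\ell D^3M^{-2},$$
which proves \eqref{four}.
\end{proof}

\begin{cor}\label{cor:repair}
There are a deterministic integer $n_*=N^{o(1)}$ and a deterministic tame number $\kappa$ with the following property. For every $\theta\in(0,\eta^2]$, there is $Y=\sum_{j\le n_*}c_jY(\Xi_j)$, with $|c_j|\le1$ and all matrices of the $\Xi_j$'s of norm at most $N$, such that $\|Y\|\le1$ and $\|(T+\theta Y)^{-1}\|\le\kappa/\theta$.
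\end{cor}

\begin{proof}
Suppose that $\|T'-T\|\le\eta^2$ and that $T'$ has exactly $D\ge1$ singular values below some $\theta'\le\eta^2$. Let $\mathcal R,\mathcal L$ be the corresponding singular spaces. Dividing the operator of Proposition \ref{prop:moments} by $t(CN)^{\ell+1}$, we get a contraction $Y'$ whose compression $Y'_0$ has $D'\ge cD/(t^4\ell)$ singular values at least $\ep$. Here $\ep\le1$ is deterministic and $1/\ep$ is tame.

Put $x=\theta'\ep/20$. In $T'\pm xY'$, the block from $\mathcal R^\perp$ to $\mathcal L^\perp$ has an inverse of norm at most $2/\theta'$. Its Schur complement $S_\pm$ is within $2x^2/\theta'=x\ep/10$ of $\Pi_{\mathcal L}T'\Pi_{\mathcal R}\pm xY'_0$. So $S_+-S_-$ has $D'$ singular values at least $1.8\,x\ep$, and one of $S_\pm$ has $\lceil D'/2\rceil$ singular values at least $0.9\,x\ep$. The triangular factors of the block decomposition, and their inverses, have norms at most $1.1$. For this sign, $T'\pm xY'$ thus has at most $D-D'/2$ singular values below $\theta'\ep^2/40$.

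Start from $T'=T$ and $\theta'=\theta$, and iterate. The perturbations have total norm at most $\theta$, and $D$ reaches $0$ in at most $n_*=O(t^4\ell\log d)$ steps. We take $\kappa=(40/\ep^2)^{n_*}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:det}}
It remains to prove the lower bound in \eqref{goal}. In this subsection, the dimension in which we prove it is called $N'$, and primes refer to this dimension. Let $k'$ be the least multiple of $\dim\rho$ which exceeds $N'^{\,1-b/2}$, and let $N=N'-k'$. By the hook content formula,
\begin{equation}\label{dd}
d'-d\le N^{-b/2+o(1)}d .
\end{equation}
A Haar unitary matrix of size $n$ is the product of a complex reflection and of an independent Haar unitary matrix of size $n-1$. So we can couple the Haar matrices of sizes $N'$ and $N$ in such a way that $U_i'-U_i\oplus I$ has rank at most $k'$.

Suppose that $U$ satisfies \eqref{flat} and \eqref{gap}. We choose below two numbers $\delta,s>0$ with tame inverses. Let $\rho,x_i,y$ be given by Lemma \ref{lem:aux}, and $Y$ by Corollary \ref{cor:repair} with $\theta=s^2$. Every tame bound below is deterministic.

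\medskip
\noindent{\bf Step 1: writing $Y$ with nilpotent chains.}
For a tuple $X=(X_i)$ of rectangular matrices, write $L[X]=\sum_iX_i\ot a_iu_i$. Let $\mathcal Y\in M_N(\C)\ot M_m(\C F)$ be the combination, with coefficients $c_j$, of the sums $\sum_\alpha E_\alpha\ot b_\alpha w_\alpha$ attached to the $\Xi_j$'s. We claim that
\begin{equation}\label{network}
\mathcal Y=L[X^{\rm out}]\,\Gamma\,\big(I-L[J]\Gamma\big)^{-1}L[X^{\rm in}],\qquad\Gamma=\bigoplus_{v=1}^{n_0}\gamma_{i(v)}u_{i(v)}^{-1},
\end{equation}
where $n_0=k'/\dim\rho$, where the $n_0\times n_0$ matrices $J_i$ are strictly triangular for a common decomposition into $O(\ell)$ blocks, and where $J_i,X_i^{\rm in},X_i^{\rm out}$ have tame norms.

Indeed, each $\beta_ew_e$ is a scalar times an alternating product of factors $\gamma_iu_i^{-1}$ and $a_{i'}u_{i'}$. For each $j\le n_*$, each layer $l\le\ell$, each $e$ and each factor $\gamma_iu_i^{-1}$ of $\beta_ew_e$, we create a group of $k$ indices $v$ with $i(v)=i$. Consecutive groups of one product are joined by $I_k$. The last group of every product of layer $l-1$ is joined to the first group of the product $e$ of layer $l$ by $\Xi^l_e$, times the scalar. Each of these blocks is put in the matrix $J_{i'}$ for which $a_{i'}u_{i'}$ is the intermediate factor. In the same way, the $\Xi^1_e$'s give $X^{\rm in}$ and the $c_j\Xi^{\ell+1}_i$'s give $X^{\rm out}$. This uses $O(n_*\ell k)=N^{1-b+o(1)}$ indices, which is less than $n_0$. The others are left isolated.

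\medskip
\noindent{\bf Step 2: attaching the chains.}
Let $\mathbf x=\bigoplus_vx_{i(v)}$ and $\mathbf y=\bigoplus_vy$. On $\C^{N'}=\C^N\oplus(\C^{n_0}\ot\C^{\dim\rho})$, define
$$\wt U_i=\begin{pmatrix}U_i&-sX_i^{\rm out}\mathbf x\\ s\,\mathbf yX_i^{\rm in}&Z_i\end{pmatrix},\qquad Z_i=I\ot\rho(u_i)-\mathbf yJ_i\mathbf x .$$
For a unitary representation $V$, the resolvent identity gives
$$\mathbf x\,L(Z\ot V)^{-1}\mathbf y=\wt\Gamma\big(I-L[J](V)\,\wt\Gamma\big)^{-1},\qquad\wt\Gamma=\mathbf x\,L(I\ot\rho\ot V)^{-1}\mathbf y .$$
By Lemma \ref{lem:aux}(b), $\|\wt\Gamma-\Gamma(V)\|\le\delta$. The inverses here and in \eqref{network} are Neumann sums with $O(\ell)$ terms, so
\begin{equation}\label{self}
\big\|L[X^{\rm out}](V)\;\mathbf x\,L(Z\ot V)^{-1}\mathbf y\;L[X^{\rm in}](V)-\mathcal Y(V)\big\|\le\kappa_1\delta ,
\end{equation}
where $\kappa_1$ is tame and independent of $\delta$ and $s$. We fix $\delta=1/(4t\kappa\kappa_1)$.

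Decompose $(\C^{N'})^{\ot t}$ as the sum of $(\C^N)^{\ot t}$ and of its orthogonal complement. The first diagonal block of $L(\wt U^{\ot t})$ is $L(U^{\ot t})$. For $s=0$, the second one is a direct sum of matrices $L(Z^{\ot j}\ot U^{\ot(t-j)})$ with $j\ge1$. Each of these is block triangular with $O(t\ell)$ blocks, its norm is tame, and its diagonal consists of copies of $L(\rho^{\ot j}\ot U^{\ot(t-j)})$. By Lemma \ref{lem:aux}(a), the second block therefore has a tame inverse. This remains true if $s$ is smaller than the inverse of a suitable tame number.

In the Schur complement of the second block, the terms of order $s^2$ are those in which one tensor factor leaves $\C^N$ and comes back. Each of the $t$ factors contributes the first term of \eqref{self}, with $V=U^{\ot(t-1)}$. Everything commutes with $\mathfrak S_t$, so we may restrict to $H'$, whose part in $(\C^N)^{\ot t}$ is $H$. By \eqref{defY}, the Schur complement in $L(\pi'\wt U)$ is then
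$$T+s^2Y+\mathcal E,\qquad\|\mathcal E\|\le s^2/(4\kappa)+\kappa_2s^3,$$
where $\kappa_2$ is tame and independent of $s$. We fix $s$, with $1/s$ tame, so small that $\kappa_2s\le1/(4\kappa)$ and $2s^2\le\eta^4$.

This Schur complement is within $\eta^4$ of $T$, and by Corollary \ref{cor:repair} its inverse has a tame norm. By \eqref{flat} and \eqref{dims}, $T$ has at most $2mtN^{-2b}d$ singular values below $\eta$. For each of its other singular values $\sigma$, we have $(\sigma-\eta^4)^2\ge(1-C\eta^2)(\sigma^2+\eta^4)$. Finally, the second block has dimension $m(d'-d)$ and a tame inverse. With \eqref{dd}, we obtain
\begin{equation}\label{lower}
\log|\det L(\pi'\wt U)|\ge d\,\Lambda_N-N^{-b/2+o(1)}d .
\end{equation}

\medskip
\noindent{\bf Step 3: back to the Haar measure.}
Consider the polynomial $f(M_1,\dots,M_r)=\det\sum_ia_i\ot\pi'(M_i)$, which is non zero by \eqref{lower}. For $g\in GL_{N'}(\C)$,
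$$f(gM_1,\dots,gM_r)=(\det g)^{e}f(M_1,\dots,M_r),\qquad e=mtd'/N'.$$
So $f$ is homogeneous of degree $e$ in the first rows of the $M_i$'s. Using a suitable $g$, we see that it has degree at most $e$ along any rank one perturbation of one of the $M_i$'s. The matrices $\wt U_i$ have tame norms, and $\wt U_i-U_i'$ has rank at most $3k'$. Since $k'e\,N^{o(1)}=N^{-b/2+o(1)}d$, Lemma \ref{lem:app} and Markov's inequality show that, with probability tending to one,
$$\log|f(U')|\ge\log|f(\wt U)|-N^{-b/4}d .$$
Together with \eqref{lower}, \eqref{dd} and Proposition \ref{prop:flat}, this is the lower bound in \eqref{goal}.\hfill$\square$

\subsection{Proofs of Theorem \ref{thm:esd} and of the corollaries}
The eigenvalues of $P(\pi U)$ lie in a fixed disc. So the functions $z\mapsto d^{-1}\log|\det(P(\pi U)-z)|$ are bounded in $L^2$ of any compact set, uniformly in $N$ and $U$. By Theorem \ref{thm:det} and uniform integrability, they converge to $\log\Delta(P-z)$ in $L^1(\mathbb P\ot dz)$ on compact sets. Taking Laplacians proves Theorem \ref{thm:esd}, and Corollary \ref{cor:sum} is a special case.

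Since the sequence of partitions in Hypothesis \ref{hyp} is arbitrary, the expected bounded Lipschitz distance to $\mu_P$ tends to $0$ uniformly over the partitions of $t$. The eigenvalue distribution of \eqref{model} is a deterministic convex combination of those of the $P(\pi_\lambda U)$'s, and Corollary \ref{cor:tensor} follows.\hfill$\square$

\appendix
\section{A polynomial inequality}

\begin{lemma}\label{lem:app}
Let $f$ be a non zero polynomial in the entries of $M_1,\dots,M_r\in M_N(\C)$, which has degree at most $e$ along every rank one perturbation of one of the $M_i$'s. Let $U_1,\dots,U_r$ be independent Haar unitary matrices, let $k\ge1$ and $K\ge2$, and let $f^*(U)$ be the supremum of $|f(M)|$ over the $M$'s such that $\|M_i\|\le K$ and $\operatorname{rank}(M_i-U_i)\le k$ for all $i$. Then, for a universal constant $C$,
$$0\le\E\log\frac{f^*(U)}{|f(U)|}\le C\,r\,k\,e\log(KN).$$
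\end{lemma}

\begin{proof}
The function $\log|f|$ is integrable, since $f$ is real analytic and non zero on $U(N)^r$. For $M$ as in the statement, $M_iU_i^*=X_i\oplus I$, where $X_i$ acts on a subspace of dimension at most $2k$. In each singular value of $X_i$, $f$ is a polynomial of degree at most $e$. So we may replace this singular value by a complex number of modulus one, and lose at most a factor $K^e$. The $X_i$'s are then unitary, hence products of at most $2k$ complex reflections
$$R(a,x)=I-\frac{2aa^*}{|a|^2+\mathrm ix},\qquad a\in\C^N,\ x\in\mathbb R,$$
where we can impose $|a|^4+x^2=1$.

As a function of one reflection, $(|a|^2+\mathrm ix)^ef$ is a polynomial $g$ of degree at most $2e$ in $n=2N+1$ real variables. The Remez inequality of Brudnyi and Ganzburg \cite{BG} states that, for any subset $S$ of relative volume $v$ of the cube $[-1,1]^n$, the supremum of $|g|$ on the cube is at most $(4n/v)^{2e}\sup_S|g|$. For $(a,x)$ uniform in the cube, it follows that
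$$\E\log|g|\ge\log\sup|g|-2e(1+\log4n).$$
Also, $\big||a|^2+\mathrm ix\big|\le3N$ on the cube. So replacing one given reflection by a random one lowers $\log|f|$ by at most $Ce\log(2N)$ on average.

We do this for the $2kr$ reflections in turn. We get
$$\log f^*(U)\le\E_R\log|f(R_1U_1,\dots,R_rU_r)|+Crke\log(KN),$$
where the $R_i$'s are products of $2k$ random reflections, independent of $U$. Since $(R_iU_i)_i$ has the same law as $(U_i)_i$, the lemma follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AO} C.~Akemann, P.~Ostrand, \emph{Computing norms in group $C^*$-algebras}, Amer. J. Math. 98 (1976).
\bibitem{BD} A.~Basak, A.~Dembo, \emph{Limiting spectral distribution of sums of unitary and orthogonal matrices}, Electron. Commun. Probab. 18 (2013).
\bibitem{BSS} S.~Belinschi, P.~\'Sniady, R.~Speicher, \emph{Eigenvalues of non-Hermitian random matrices and Brown measure of non-normal operators: Hermitian reduction and linearization method}, Linear Algebra Appl. 537 (2018).
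\bibitem{BCR} F.~Benaych-Georges, G.~C\'ebron, J.~Rochet, \emph{Fluctuation of matrix entries and application to outliers of elliptic matrices}, arXiv:1602.02929.
\bibitem{BC} C.~Bordenave, B.~Collins, \emph{Strong asymptotic freeness for independent uniform variables on compact groups associated to nontrivial representations}, Invent. Math. 237 (2024).
\bibitem{Brown} L.~G.~Brown, \emph{Lidskii's theorem in the type II case}, in Geometric methods in operator algebras (Kyoto, 1983), Longman, 1986.
\bibitem{BG} Yu.~Brudnyi, M.~Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. 7 (1973).
\bibitem{CGTV} C.-F.~Chen, J.~Garza-Vargas, J.~Tropp, R.~van Handel, \emph{A new approach to strong convergence}, arXiv:2405.16026.
\bibitem{CGV} C.-F.~Chen, J.~Garza-Vargas, R.~van Handel, \emph{A new approach to strong convergence II. The classical ensembles}, arXiv:2412.00593.
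\bibitem{CKMYZ} B.~Collins, Y.~Kitagawa, A.~Miyagawa, W.~Yuan, P.~Zhong, \emph{Brown measures and spectral convergence for arbitrary GUE polynomials}, arXiv:2611.12785.
\bibitem{CS} B.~Collins, P.~\'Sniady, \emph{Integration with respect to the Haar measure on unitary, orthogonal and symplectic group}, Comm. Math. Phys. 264 (2006).
\bibitem{CGH} N.~Cook, A.~Guionnet, J.~Husson, \emph{Spectrum and pseudospectrum for quadratic polynomials in Ginibre matrices}, arXiv:2008.08833.
\bibitem{GKZ} A.~Guionnet, M.~Krishnapur, O.~Zeitouni, \emph{The single ring theorem}, Ann. of Math. 174 (2011).
\bibitem{HL} U.~Haagerup, F.~Larsen, \emph{Brown's spectral distribution measure for $R$-diagonal elements in finite von Neumann algebras}, J. Funct. Anal. 176 (2000).
\bibitem{HS} U.~Haagerup, H.~Schultz, \emph{Brown measures of unbounded operators affiliated with a finite von Neumann algebra}, Math. Scand. 100 (2007).
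\bibitem{Hall} M.~Hall, \emph{Coset representations in free groups}, Trans. Amer. Math. Soc. 67 (1949).
\bibitem{Han1} Y.~Han, \emph{Brown measure convergence for the spectrum of polynomials in Ginibre matrices}, arXiv:2606.01664.
\bibitem{Han2} Y.~Han, \emph{Universality of Brown measure convergence for non-Gaussian matrix polynomials with adjoints}, arXiv:2611.20657.
\bibitem{Higman} G.~Higman, \emph{The units of group-rings}, Proc. London Math. Soc. 46 (1940).
\bibitem{Kielak} D.~Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. 33 (2020).
\bibitem{MS} M.~Magee, M.~de la Salle, \emph{Strong asymptotic freeness of Haar unitaries in quasi-exponential dimensional representations}, arXiv:2409.03626.
\bibitem{MSS} J.~Mingo, P.~\'Sniady, R.~Speicher, \emph{Second order freeness and fluctuations of random matrices II. Unitary random matrices}, Adv. Math. 209 (2007).
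\bibitem{Neumann} B.~H.~Neumann, \emph{On ordered division rings}, Trans. Amer. Math. Soc. 66 (1949).
\bibitem{Sauer} R.~Sauer, \emph{Power series over the group ring of a free group and applications to Novikov--Shubin invariants}, in High-dimensional manifold topology, World Scientific, 2003.
\bibitem{Sniady} P.~\'Sniady, \emph{Random regularization of Brown spectral measure}, J. Funct. Anal. 193 (2002).
\end{thebibliography}

\end{document}
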